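# Constant mean curvature spheres in homogeneous three-manifolds diffeomorphic to ℝ³ are embedded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every immersed sphere of constant mean curvature in a homogeneous Riemannian manifold diffeomorphic to $\mathbb R^3$ is embedded. This settles a conjecture stated by Meeks, Mira and Pérez. The cases that were open are left invariant metrics on $\widetilde{\mathrm{SL}}(2,\mathbb R)$, on $\widetilde{\mathrm E}(2)$, and on the non-unimodular groups with Milnor invariant greater than one. The proof sweeps the sphere by planes and compares it with its tangent Killing cylinders.

## 1. Introduction

Meeks, Mira, Pérez and Ros [MMPR1, MMPR2] classified the immersed constant mean curvature (CMC) spheres in homogeneous three-manifolds. If the manifold $X$ is diffeomorphic to $\mathbb R^3$, there is one sphere, up to isometry, for each mean curvature $H>\mathrm{Ch}(X)/2$, where $\mathrm{Ch}$ is the Cheeger constant. They showed that each sphere bounds an *immersed* ball. The conjecture that the spheres are embedded is stated in [MMP, Remark 1.4]. We prove it.

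**Theorem.** *Every immersed CMC sphere in a homogeneous Riemannian manifold diffeomorphic to $\mathbb R^3$ is embedded.*

The topological hypothesis is needed, since some Berger spheres contain non-embedded CMC spheres (Torralbo [To]).

**Previous results.** The manifold $X$ is isometric to a Lie group with a left invariant metric. The group is either a semidirect product $\mathbb R^2\rtimes_A\mathbb R$ or $\widetilde{\mathrm{SL}}(2,\mathbb R)$; see [Mi, MP]. Embeddedness for all $H$ was known in the following cases:

- constant curvature, by Hopf's theorem;
- a four-dimensional isometry group, through the theorem of Abresch and Rosenberg [AR];
- the standard metric of $\mathrm{Sol}_3$, by Daniel and Mira [DM] and Meeks [Me];
- $\mathbb R^2\rtimes_A\mathbb R$ when $A$ has real eigenvalues, by Meeks, Mira and Pérez [MMP] combined with [MMPR2].

The last result contains the others. It uses an algebraic open book decomposition, which the remaining groups do not have. In $\mathrm{Nil}_3$, one of the known cases, Espinar and Mira [EM] recently proved that the spheres are isoperimetric.

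**What is new.** We treat all the remaining groups, with every left invariant metric and every mean curvature. They are $\widetilde{\mathrm{SL}}(2,\mathbb R)$ and the semidirect products for which $A$ has non-real eigenvalues.

**Method.** The starting point is the proof of the Hadamard–Stoker theorem in Killing submersions by Espinar and de Oliveira [EO], which follows [EGR]. They sweep a surface by planes ruled by Killing orbits. Comparison with these planes makes the sections convex, and this prevents self-intersections from forming.

We sweep by cosets of two-dimensional subgroups. No convexity of the sections is available, so we compare the sphere with its tangent Killing cylinders *of the same mean curvature*. For $x\in X$, the displacement of these cylinders from $x$ is a function $g$ on an annulus in the sphere. Its critical zeros are exactly the points of the annulus that map to $x$. A first self-contact would force $\{g<0\}$ to have a relatively compact component. A monotonicity property confines such a component to half a period, and a Wirtinger-type inequality then excludes it.

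We also borrow the continuity method in $H$ from [DM, MMPR1], the viewpoint of generating functions and their minimax points (see [V]), and the ordering of maximizers from the theory of twist maps (see [Ba]). No theorem from the last two subjects is used.

## 2. Preliminaries

Let $X$ be a Lie group diffeomorphic to $\mathbb R^3$, with a left invariant metric, identity $e$ and Lie algebra $\mathfrak g$. For an immersed surface $f$ with unit normal $N$, let $G=f^{-1}N\in\mathbb S^2\subset\mathfrak g$ be the left invariant Gauss map. Put $h=\operatorname{div}N=2H$. We orient CMC spheres so that $h\ge0$.

We use the following results from [MMPR2, Theorems 1.1 and 1.2, and §3.1].

> CMC spheres exist exactly for $h>\mathrm{Ch}(X)$. For each such $h$ the sphere is unique up to left translation, and the spheres form a real-analytic family. The map $G$ is a diffeomorphism. Each sphere has a center: a point such that every isometry fixing it preserves the sphere.

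We parametrize the family by the Gauss map. Thus $f_h:\mathbb S^2\to X$ and $G(p)=p$.

For large $h$, after a left translation,
$$f_h(p)=\exp\big(\tfrac2h(p+o(1))\big)\quad\text{in }C^2. \tag{2.1}$$
To see this, rescale exponential coordinates by $h/2$, so that the metric tends to the Euclidean one. The implicit function theorem gives small normal graphs over the unit sphere with $\operatorname{div}N=2+\ell$, where $\ell$ is a first spherical harmonic. The identity $\int(\operatorname{div}N-2)\langle N,F\rangle=0$ for right invariant Killing fields $F$ forces $\ell=0$. Uniqueness gives (2.1).

Identify the tangent plane at $p$ with $p^\perp\subset\mathfrak g$ by left translation. Then $dG$ is an endomorphism of $p^\perp$, and
$$\operatorname{tr}dG=h+\operatorname{tr}\operatorname{ad}_G,\qquad
\langle dG(v),w\rangle-\langle dG(w),v\rangle=\langle G,[v,w]\rangle,\qquad \det dG>0. \tag{2.2}$$
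The first identity holds because a left invariant field $Y$ has divergence $-\operatorname{tr}\operatorname{ad}_Y$. The second is the exterior derivative of $\langle G,f^{-1}df\rangle=0$. The determinant never vanishes, and is positive for large $h$.

Below, $(v,w)$ is an orthonormal tangent frame with dual forms $\omega_1,\omega_2$. On other forms and functions, subscripts $1,2$ denote components and derivatives in this frame. For $s\in[-1,1]$ we write $S=\sqrt{1-s^2}$.

We need one elementary observation. Suppose two sheets with $\operatorname{div}N=h>0$ are tangent with opposite normals. Write the second as the graph of a function $j$ over the first, with $j>0$ on the side to which the first normal points. Comparing mean curvatures gives
$$\Delta j>0\quad\text{at the point of tangency}. \tag{2.3}$$

### 2.1. Real eigenvalues

This case is due to [MMP]. We include a short proof for CMC spheres.

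Use coordinates $(x_1,x_2,z)$ on $\mathbb R^2\rtimes_A\mathbb R$ in which the $x_1$-axis is an eigenline of $A$. Let $E_1$ be the left invariant unit field along $\partial_{x_1}$. It spans an ideal. The function $z\circ f$ has exactly two critical points, so each of its regular level sets is a single closed curve.

On the circle $C=\{\langle G,E_1\rangle=0\}$, (2.2) shows that $dG$ is symmetric and definite. Thus $\langle dG(E_1),E_1\rangle\ne0$, and $C$ is transverse to the regular level curves. It therefore meets each of them exactly twice, and $x_2$ is strictly monotone on the two resulting arcs.

The two components of $\mathbb S^2\setminus C$ are consequently graphs $x_1=F_\pm(x_2,z)$ over the same bounded domain, where $\pm\langle G,E_1\rangle>0$. The circle $C$ projects injectively onto the boundary, where $F_+=F_-$. An interior minimum of $F_+-F_-$ would contradict (2.3) after a translation in $x_1$. Hence $F_+>F_-$ in the interior, and $f$ is embedded.

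### 2.2. The first self-contact

Suppose from now on that the Theorem fails in $X$. By (2.1) and the openness of embeddedness, there is $h_0>\mathrm{Ch}(X)$ such that $f_h$ is embedded for $h>h_0$ and $f_{h_0}$ is not. For $h>h_0$, let $B_h$ be the bounded open region enclosed by $f_h$. It is connected, and $N$ points out of it.

**Lemma 2.1.** *A multiple point $x_0$ of $f_{h_0}$ has exactly two preimages, $p$ and $-p$. For each small $\varepsilon\neq0$, the point $x_0\exp(\varepsilon p)$ lies in $B_h$ for all $h>h_0$ close enough to $h_0$.*

*Proof.* Transverse intersections persist, so the sheets through $x_0$ are tangent. Injectivity of $G$ gives the first assertion.

Choose local coordinates $(y,t)$ in which the sheets are $t=0$ and $t=j(y)$, with $N(p)=\partial_t$. The winding number of $f_{h_0}$ about $(y,t)$ is $k+1_{\{t<0\}}+1_{\{t>j(y)\}}$ for some integer $k$. It takes only the values $0$ and $1$, because $f_{h_0}$ is a limit of embeddings. By (2.3), $j>0$ somewhere, so $k=0$. Hence the winding number about $x_0\exp(\varepsilon p)$ is $1$, and it remains $1$ for nearby $h$. ∎

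## 3. A criterion that excludes self-contact

A **sweep** consists of the following data:

- an open annulus $\mathbb A\subset\mathbb S^2$;
- an open set of pairs $(h,x)$, called *admissible*, that contains all pairs with $x\in f_h(\mathbb A)$ and all pairs with $h>h_0$ and $x\in B_h$;
- for each admissible pair, an open subannulus $D\subset\mathbb A$ and a smooth function $g:D\to\mathbb R$.

We require four properties.

**(S1)** The universal cover of $D$ has coordinates in which
$$\widetilde D=\{(\theta,u):\theta\in\mathbb R,\ u_-(\theta)<u<u_+(\theta)\},$$
with $u_\pm$ continuous and increasing. The deck group is generated by translation by $(2T,2T)$, for some $T>0$. We call the curves $\theta=\text{const}$ *meridians*. The set $\Gamma=\{g_u=0\}$ is compact in $D$. On each meridian, $g_u>0$ near the lower end and $g_u<0$ near the upper end.

**(S2)** The set $\{(h,x,p):p\in D\}$ is open. The functions $\theta,u,g$ are smooth in $(x,p)$, and depend continuously on $h$ together with their derivatives. The compact set $\Gamma$ is upper semicontinuous in $(h,x)$.

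**(S3)** For $p\in\mathbb A$, we have $f_h(p)=x$ if and only if $p\in D$, $g(p)=0$ and $dg(p)=0$. In that case $p$ is a nondegenerate saddle of $g$. Moreover, the derivative of $g(p)$ with respect to $x$ in the direction $N(p)$ is negative.

**(S4)** For large $h$, the set $\Gamma$ meets each meridian exactly once. For such $h$ there is also a point $x\in B_h$ for which $g>0$ on $\Gamma$.

A component of $\{g<0\}$ *reaches the lower end* if it contains an initial segment of a meridian. Reaching the upper end is defined similarly. The component is **trapped** if it reaches neither end, and is a **bridge** if it reaches both.

Choose a compact annulus $D'\subset D$, bounded by two smooth graphs over $\theta$, whose interior contains $\Gamma$. Outside $D'$, the function $g$ decreases along meridians towards the ends. So a negative component reaches an end exactly when it contains a point beyond the corresponding boundary circle of $D'$. By (S2), the same $D'$ works for nearby pairs $(h,x)$.

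**Proposition 3.1.** *If a sweep has no trapped component for any admissible pair, then no point of $\mathbb A$ maps to a multiple point of $f_{h_0}$.*

*Proof.* **Step 1: points inside the sphere have no bridge.** A bridge is witnessed by a compact path on which $g<0$. Having one is therefore an open condition on $(h,x)$.

It is also a closed condition on the connected set $\mathcal I=\{(h,x):h>h_0,\ x\in B_h\}$. Indeed, along a sequence converging in $\mathcal I$, take a Hausdorff limit of negative paths crossing $D'$. The limit is a connected subset of $\{g\le0\}$ that meets both boundary circles of $D'$. By (S3), zero is a regular value of $g$. The component of $\{g\le0\}$ containing the limit is thus a connected surface with boundary, and its interior is a bridge.

By (S4), some pair in $\mathcal I$ has no bridge. Hence none has. By openness, no admissible pair in the closure of $\mathcal I$ has a bridge.

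**Step 2: every saddle joins the two ends.** Let $h\ge h_0$, $p\in\mathbb A$ and $x=f_h(p)$. The function $g$ has two negative sectors at $p$. By the hypothesis and Step 1, the component containing each sector reaches exactly one end. Call $p$ a *pass* if these two ends are different.

Reaching a given end from a given sector is an open condition in $(h,p)$: use a path that leaves $p$ in a direction where the Hessian is negative. So being a pass is locally constant on $[h_0,\infty)\times\mathbb A$. For large $h$, (S4) shows that $g<0$ on the meridian through $p$, except at $p$ itself. Hence every $p$ is a pass, for every $h\ge h_0$.

**Step 3.** Suppose $x_0=f_{h_0}(p)$ is a multiple point, with $p\in\mathbb A$. By Step 2 there is a compact path through $p$, running from below $D'$ to above $D'$, on which $g<0$ except at $p$. Replace $x_0$ by $x_0\exp(\varepsilon p)$ with $\varepsilon>0$ small. By (S3), $g$ becomes negative on the whole path, so there is a bridge. By Lemma 2.1 the new pair lies in the closure of $\mathcal I$. This contradicts Step 1. ∎

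The next lemma limits the size of a trapped component.

**Lemma 3.2.** *Assume (S1) and the following two conditions.*

- **(T1)** *For some positive function $\mu(\theta)$, the product $\mu g_u$ is increasing in $\theta$ at fixed $u$.*
- **(T2)** *For some constant $C>0$, we have $g_u(\theta,u+T)<C\,g_u(\theta,u)$ whenever both sides are defined.*

*Then each connected lift $\Omega\subset\widetilde D$ of a trapped component has compact closure in $\widetilde D$, and $u(\Omega)$ is an interval of length at most $T$.*

*Proof.* Let $U^*$ be the set of values of $u$ that maximize $g(\theta,\cdot)$ for some $\theta$.

We first show that $u(\Omega)$ misses $U^*$. Let $u^*$ be a maximizer at $\theta_0$, and suppose $(\theta,u^*)\in\Omega$ with $\theta\ge\theta_0$. For $u_-(\theta)<u<u^*$, the rectangle $[\theta_0,\theta]\times[u,u^*]$ lies in $\widetilde D$. By (T1),
$$\mu(\theta)\,[g(\theta,u^*)-g(\theta,u)]\ge\mu(\theta_0)\,[g(\theta_0,u^*)-g(\theta_0,u)]\ge0 .$$
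So $\Omega$ reaches the lower end, which is a contradiction. If $\theta\le\theta_0$, the same argument shows that $\Omega$ reaches the upper end.

Next, two maximizers $u'<u''$ on one meridian satisfy $u''-u'\le T$. Otherwise (T2) would give
$$0\le\int_{u'+T}^{u''}g_u\,du<C\int_{u'}^{u''-T}g_u\,du\le0 .$$

Now suppose $U^*$ misses an interval $(a,b)$. Consider the set of $\theta$ having a maximizer $\le a$, and the set of $\theta$ having a maximizer $\ge b$. By (S1) they are closed and nonempty, and they cover $\mathbb R$. So they meet, and $b-a\le T$.

This bounds the length of $u(\Omega)$. Since $\Omega$ lies over $D'$, its closure is compact. ∎

Sections 4 and 5 are independent of each other, and each has its own notation.

## 4. Semidirect products with non-real eigenvalues

Write points as $(P,z)\in\mathbb R^2\times\mathbb R$. The metric is $\|e^{-zA}dP\|^2+dz^2$ for a Euclidean norm $\|\cdot\|$. We may assume $\tau=\operatorname{tr}A\ge0$.

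Choose a second inner product "$\cdot$" and an orientation on $\mathbb R^2$ so that $e^{zA}$ is $e^{\tau z/2}$ times the rotation by $-\beta z$, with $\beta>0$. Scale this inner product to have the same area form as $\|\cdot\|$. Put $e_t=(\cos t,\sin t)$ and $e_t^\perp=\partial_te_t$.

Let $\varphi_0(t)$ be the support function of the unit ellipse of $\|\cdot\|$. It is $\pi$-periodic and satisfies $\varphi_0+\varphi_0''=\varphi_0^{-3}$. Set
$$\varphi(\theta,z)=e^{\tau z/2}\varphi_0(\theta+\beta z),\qquad r=\varphi+\varphi_{\theta\theta}=\varphi\,\varphi_0^{-4}>0 .$$

Let $E_3=\partial_z$. At $G=-E_3$, (2.2) shows that $dG$ is symmetric and definite, with trace $h-\tau$. Thus $h\ne\tau$ throughout the family, and so $h>\tau$.

### 4.1. Coordinates on the sphere

Let $\mathbb A=\mathbb S^2\setminus\{\pm E_3\}$ and $\nu(t)=\varphi_0e_t+\varphi_0'e_t^\perp$. On the universal cover of $\mathbb A$, write
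$$G=S\nu(t)+sE_3,\qquad v=e_t^\perp/\varphi_0,\qquad w=-s\nu+SE_3,\qquad \theta=t-\beta z,$$
where $f=(P,z)$. Then $dG=S\varphi_0^{-2}\,dt\;v+S^{-1}ds\;w$. Left translating the frame gives $dz=S\omega_2$ and
$$e_\theta\cdot dP+\varphi\frac sS\,dz=0,\qquad e_\theta^\perp\cdot dP+\varphi_\theta\frac sS\,dz=\varphi\varphi_0^{-2}\omega_1. \tag{4.1}$$
The exterior derivative of the first equation, and the trace identity in (2.2), give
$$s_1=S^2\varphi_0^{-2}\theta_2,\qquad S\varphi_0^{-2}\theta_1+s_2/S=h+\tau s .$$

Define
$$\eta(s)=\int_0^s\frac{d\xi}{h+\tau\xi},\qquad m=z-\eta(s),\qquad u=\theta+\beta m=t-\beta\eta(s).$$
The two preceding equations become
$$(m_1,m_2)=\rho\,(-\theta_2,\theta_1),\qquad \rho=\frac{S^2}{\varphi_0^2(h+\tau s)}>0. \tag{4.2}$$

By (2.2), $du\wedge ds=dt\wedge ds$ is a positive multiple of $\omega_1\wedge\omega_2$. In particular $du\neq0$, so $d\theta\ne0$ by (4.2). Thus $d\theta\wedge du=\beta\rho|d\theta|^2\omega_1\wedge\omega_2$ is also positive. It follows that
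$$\text{along } u=\text{const},\text{ as } s \text{ increases, } \theta \text{ strictly decreases and } m,\ z \text{ strictly increase.} \tag{4.3}$$

Let $z_\pm$ be the heights at $G=\pm E_3$, and let $m_\pm=z_\pm-\eta(\pm1)$. Every curve $u=\text{const}$ joins the two poles. Hence $(\theta,m)$ are global coordinates on the cover of $\mathbb A$, with range $\mathbb R\times(m_-,m_+)$. Also $z_-<z<z_+$ on $\mathbb A$, so the poles do not map to multiple points.

### 4.2. The sweep

Call $x=(P_0,z_0)$ admissible if $z_-<z_0<z_+$. On the interval $(\eta(-1),\eta(1))$ define
$$\sigma=\eta^{-1},\qquad c=\frac{\sigma}{\sqrt{1-\sigma^2}},\qquad k=\frac{\sqrt{1-\sigma^2}}{h+\tau\sigma}.$$
Then $c'>0$, $k>0$ and $k'=-c-\tau k$. On $D=\{\eta(-1)<z_0-m<\eta(1)\}\subset\mathbb A$, set
$$g=(P-P_0)\cdot e_\theta+\int_{z_0}^z\varphi(\theta,\xi)\,c(\xi-m)\,d\xi .$$
Geometrically, take the tangent CMC cylinder invariant under translation along $e_\theta^\perp$ and follow it to height $z_0$. Then $g$ is its signed displacement from $P_0$.

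In the coordinates $(\theta,m)$, (4.1) gives
$$g_\theta=(P-P_0)\cdot e_\theta^\perp+\int_{z_0}^z\varphi_\theta\, c(\xi-m)\,d\xi,\qquad g_m=-\int_{z_0}^z\varphi\, c'(\xi-m)\,d\xi. \tag{4.4}$$
Differentiating again and using the second equation in (4.1),
$$(g\,d\theta+dg_\theta)\wedge dm=\varphi\varphi_0^{-2}\,\omega_1\wedge dm+\Big(\int_{z_0}^z r\,c(\xi-m)\,d\xi\Big)d\theta\wedge dm .$$
By (4.2), the first term on the right equals $r\,k(z-m)\,d\theta\wedge dz$. Therefore
$$g+g_{\theta\theta}=Z_m-\tau Z,\qquad Z=\int_{z_0}^z r(\theta,\xi)\,k(\xi-m)\,d\xi. \tag{4.5}$$

We check that this is a sweep. By (4.4), $g_m$ has the sign of $z_0-z$. Thus $\Gamma$ is the section $\{z=z_0\}$. Near the lower end of a meridian of $D$ we have $z<z_0$, and near the upper end $z>z_0$. This gives (S1) and (S2), with $T=\pi$.

Formula (4.4) also shows that the critical zeros of $g$ are the points with $(P,z)=(P_0,z_0)$. At such a point,
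$$g_{\theta\theta}=rk\,z_m,\qquad g_{mm}=-\varphi c'z_m,\qquad g_{\theta m}=-\varphi c'z_\theta .$$
Since $dz\ne0$, the Hessian has negative determinant. Moving $x$ in the direction $N$ changes $g$ at the rate $-\varphi S-\varphi s^2/S<0$. This proves (S3).

For large $h$, (2.1) gives $\theta_1>0$, so $z$ is strictly monotone on meridians. For $x=e$, on $\Gamma$ we have $s=o(1)$ and $g=P\cdot e_\theta=\frac2h(\varphi+o(1))>0$. This proves (S4).

### 4.3. There is no trapped component

From (4.4),
$$e^{-\tau m/2}g_m=-\int_{z_0-m}^{\eta(s)}e^{\tau\xi/2}\varphi_0(u+\beta\xi)\,c'(\xi)\,d\xi=:\Psi(\theta,u).$$
At fixed $u$, increasing $\theta$ raises the lower limit of the integral and, by (4.3), lowers the upper limit. So $\Psi$ is strictly increasing in $\theta$. This gives (T1) with $\mu=e^{\tau\theta/2\beta}$.

Place the center of the sphere at $e$. The isometry $(P,z)\mapsto(-P,z)$ preserves the sphere, so $\Psi(\theta+\pi,u+\pi)=\Psi(\theta,u)$. Hence
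$$\Psi(\theta,u+\pi)=\Psi(\theta-\pi,u)<\Psi(\theta,u).$$
This gives (T2) with $C=e^{\tau\pi/2\beta}$.

Suppose $\Omega$ is a lifted trapped component. By Lemma 3.2 it is relatively compact. Each slice $\Omega\cap\{m=\text{const}\}$ consists of $\theta$-intervals of length at most $\pi$, and $g$ vanishes at their endpoints. Multiply (4.5) by $e^{-\tau m}g$ and integrate over $\Omega$:
$$\int_\Omega e^{-\tau m}(g^2-g_\theta^2)\,d\theta\,dm=-\int_\Omega e^{-\tau m}Z\,g_m\,d\theta\,dm .$$
No regularity of $\partial\Omega$ is needed, since $g1_\Omega$ is Lipschitz with compact support.

The left side is at most zero by Wirtinger's inequality. The right side is positive, because $Z$ and $g_m$ have opposite signs and $g_m\not\equiv0$ on $\Omega$. So there is no trapped component. Proposition 3.1 now shows that $f_{h_0}$ has no multiple point. This contradiction proves the Theorem for these groups.

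## 5. The group $\widetilde{\mathrm{SL}}(2,\mathbb R)$

### 5.1. A frame adapted to the two-dimensional subalgebras

By [Mi], in a suitable oriented orthonormal basis $E_1,E_2,E_3$,
$$[Y,Y']=L(Y\times Y'),\qquad L=\operatorname{diag}(\lambda_1,\lambda_2,-\lambda_3),\qquad\lambda_i>0 .$$
Put $\beta^2=\lambda_1\lambda_2$, $A_1=\lambda_1\lambda_3$ and $A_2=\lambda_2\lambda_3$.

A plane $n^\perp$ is a subalgebra exactly when $\langle Ln,n\rangle=0$. Parametrize the unit vectors with this property and with $n_3>0$ by a solution $n(z)$ of $n'=Ln\times n$. Explicitly,
$$n_1=\sqrt{\tfrac{\lambda_3}{\lambda_1+\lambda_3}}\cos\vartheta,\qquad n_2=-\sqrt{\tfrac{\lambda_3}{\lambda_2+\lambda_3}}\sin\vartheta,$$
and with $a=|Ln|$,
$$a^2=A_1\cos^2\vartheta+A_2\sin^2\vartheta,\qquad \vartheta'=\sqrt{\beta^2+a^2}. \tag{5.1}$$
Let $T$ be the time in which $\vartheta$ increases by $\pi$. Then $n(z+T)$ is $n(z)$ rotated by $\pi$ about $E_3$.

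Set $v=Ln/a$ and $t=n\times v$. In the positive orthonormal frame $(v,t,n)$, write
$$Lv=\delta v+bt+an,\qquad Lt=bv+ct,\qquad Ln=av .$$
The determinant and the second invariant of $L$ give
$$a^2c=\lambda_1\lambda_2\lambda_3>0,\qquad 4\nu:=c\delta-b^2=\beta^2-A_1-A_2+a^2. \tag{5.2}$$
Differentiation gives
$$\begin{gathered}v'=-ct,\qquad t'=cv+an,\qquad n'=-at,\\ a'=-ab,\qquad b'=c\delta+a^2-c^2,\qquad \nu'=-\tfrac12a^2b.\end{gathered} \tag{5.3}$$

Let $\mathfrak g\cong\mathfrak{sl}(2,\mathbb R)$ act on $\mathbb R^2$. Since $[v,t]=av$, the element $v$ is nilpotent. Choose $k(0)\neq0$ in $\ker v(0)$ and solve $k'=-nk$. Since $(av)'=-[n,av]$, we have $vk=0$ for all $z$. The relations $[v,t]=Ln$, $[n,v]=Lt$ and $[t,n]=Lv$ then give
$$\begin{aligned} vk&=0,& tk&=-\tfrac a2k,& nk&=-k',\\ vk'&=-\tfrac{ac}2k,\quad& tk'&=\tfrac a2k'+\tfrac{ab}2k,\quad& nk'&=\nu k.\end{aligned} \tag{5.4}$$
Hence $k''=-\kappa k$, where $\kappa=\nu+a^2/2$, and $\det(k,k')$ is a nonzero constant.

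The line $\mathbb Rk=\ker v$ goes once around $\mathbb{RP}^1$ in time $2T$. Since $a^2c$ is constant, (5.4) shows that $av$ determines $k$ up to sign. Thus $k(z+2T)=-k(z)$, and $(\varrho,z)\mapsto\varrho k(z)$, with $\varrho>0$, is the universal covering of $\mathbb R^2\setminus\{0\}$.

Lifting the linear action gives an action $z\mapsto y\cdot z$ of $X$ on $\mathbb R$ by increasing diffeomorphisms. The vector $yk(z)$ is a positive multiple of $k(y\cdot z)$. The center of $X$ acts freely, by translations in $2T\mathbb Z$.

### 5.2. Structure equations

Let $\mathbb A=\{p\in\mathbb S^2:\langle Lp,p\rangle>0\}$. Its universal cover is parametrized by
$$G=s\,n(z)+S\,t(z),\qquad (z,s)\in\mathbb R\times(-1,1).$$
Indeed, for $p\in\mathbb A$ the function $\langle p,v(z)\rangle$ has two simple zeros in each period. By (5.3), $\langle p,t\rangle>0$ at exactly one of them. With $s=\cos\psi$, the parametrization is smooth up to $\partial\mathbb A$. The complement of $\overline{\mathbb A}$ consists of two antipodal open caps.

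Use the tangent frame $v$, $w=st-Sn$. By (5.3),
$$dG=cS\,dz\;v-(ds/S+a\,dz)\,w .$$
Introduce the forms
$$\zeta=dz+S\omega_2,\qquad \upsilon=ds-(h-aS)\,dz,\qquad \eta=\upsilon+h\zeta .$$
Since $\langle G,[v,w]\rangle=cS^2$ and $\operatorname{tr}\operatorname{ad}=0$, equations (2.2) become
$$\eta_2=cS^2\zeta_1,\qquad \eta_1=-cS^2\zeta_2,\qquad \upsilon\wedge dz>0, \tag{5.5}$$
where signs of 2-forms refer to $\omega_1\wedge\omega_2$. If $\zeta$ vanished at a point, so would $\eta$ and $\upsilon$, which is impossible. Hence
$$\zeta\wedge\upsilon=cS^2|\zeta|^2\,\omega_1\wedge\omega_2>0. \tag{5.6}$$

Fix $x\in X$ and put $y=x^{-1}f$. Define
$$\theta=y\cdot z,\qquad V=yk(z)=\varrho\,k(\theta),\qquad W=yk'(z),\qquad q=\frac{as}{2S},\qquad U=W-qV .$$
Note that
$$q_z=-bq,\qquad q_s=\frac a{2S^3}>0,\qquad aSq_s=\frac{a^2}2+2q^2. \tag{5.7}$$
From $y^{-1}dy=v\omega_1+w\omega_2$ and (5.4),
$$dV=-\tfrac{as}2\omega_2V+\zeta W,\qquad dW=\Big[-\tfrac{ac}2\omega_1+(bq-\nu)S\omega_2-\kappa\,dz\Big]V+\tfrac{as}2\omega_2W .$$
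Taking $\det(V,dV)$ gives $\zeta=\varrho^2d\theta$, and this holds up to $\partial\mathbb A$. Substituting $S\omega_2=\zeta-dz$ and using (5.7), we obtain
$$dV=q\,dz\,V+\zeta U,\qquad dU=\mu V-q\,dz\,U, \tag{5.8}$$
where
$$\mu=-\tfrac{ac}2\omega_1+(q^2+bq-\nu)\zeta-q_s(\upsilon+h\,dz).$$

Define two functions of $(z,s)$:
$$\mathcal K=\tfrac12ac^2S+h^2q_s,\qquad \mathcal V=hq_s+q^2+bq-\nu .$$
The first two equations in (5.5) can be written as
$$\omega_1\wedge\eta=cS\,dz\wedge\zeta,\qquad -\tfrac{ac}2\,\omega_1\wedge\zeta=q_s\,\eta\wedge(\zeta-dz).$$
They give $\mu\wedge\zeta=q_s\,dz\wedge\upsilon$ and $\mu\wedge\eta=\mathcal K\,\zeta\wedge dz+\mathcal V\,\zeta\wedge\upsilon-hq_s\,dz\wedge\upsilon$. Therefore
$$\mu\wedge\upsilon=\mathcal K\,\zeta\wedge dz+\mathcal V\,\zeta\wedge\upsilon-2hq_s\,dz\wedge\upsilon. \tag{5.9}$$

We will also use the identity
$$\big(\partial_z+(h-aS)\partial_s\big)\mathcal V+4q\mathcal V=\mathcal K_s. \tag{5.10}$$
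To check it, compare powers of $h$. The coefficient of $h^2$ is $q_{ss}$ on both sides. The coefficient of $h$ on the left is $6qq_s-aSq_{ss}=0$. By (5.3) and (5.7), the remaining terms on the left are
$$(2q+b)\big(-bq-\tfrac{a^2}2-2q^2\big)+b'q+\tfrac{a^2b}2+4q(q^2+bq-\nu)=q(b'-a^2-b^2-4\nu)=-c^2q .$$
This equals $\partial_s(ac^2S/2)$.

### 5.3. Coordinates and admissible points

A *trajectory* is a maximal solution, with $|s|<1$, of
$$ds/dz=h-a(z)S .$$
These are the Gauss images of CMC cylinders ruled by parabolic Killing orbits. By (5.5) and (5.6), **$\theta$ is a strictly decreasing function of $z$, with negative derivative, along each trajectory.**

The function $z-\theta$ is periodic on the closed strip, so it is bounded. Each trajectory therefore lives on a bounded interval of $z$. Since $h>0$, it enters through $s=-1$ and exits through $s=1$. In the coordinates $(z,\psi)$ it is transverse to both boundary lines.

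Label a trajectory by its entry time $u$. Its exit time $z_+(u)$ is increasing in $u$. Its value $s(u,\xi)$ at time $\xi$ satisfies
$$s_u<0,\qquad s(u+T,\xi+T)=s(u,\xi).$$

On the lines $s=\pm1$ we have $\varrho^2d\theta=dz$, so $\theta$ increases with $u$ there. Thus $(\theta,u)$ are global coordinates on the cover of $\mathbb A$, and their range lies between two increasing graphs. As $u$ increases, each meridian runs from $s=-1$ to $s=1$.

Let $z_b(\theta)$ and $z_t(\theta)$ be the values of $z$ at the bottom and top of this meridian. We have $z_b<z_t$, because $z=u$ at the bottom and $z>u$ at the top. Call $x$ **admissible** if
$$z_b(\theta)<\theta<z_t(\theta)\quad\text{for all }\theta. \tag{5.11}$$
This is an open condition on $(h,x)$. The next lemma is a form of the transversality lemma in [MMP].

**Lemma 5.1.** *The points of $B_h$ and of $f_h(\mathbb S^2\setminus\partial\mathbb A)$ are admissible. Points of $\partial\mathbb A$ do not map to multiple points.*

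*Proof.* Fix $x$ and $\theta$. Define $\Phi:X\to\mathbb R$ by $\Phi(x')=(x'^{-1}x)\cdot\theta$. By (5.4), its gradient, left translated to $\mathfrak g$, is $n(\Phi)$.

A critical point of $\Phi\circ f$ therefore has $G=\pm n(z)$ with $z=\Phi\circ f$. It is an endpoint of the meridian $\theta$. So $\Phi\circ f$ has exactly two critical points: its unique minimum, with value $z_b(\theta)$, and its unique maximum, with value $z_t(\theta)$.

Now $\Phi(x)=\theta$, and $\Phi$ has no critical point in $X$. This gives (5.11) in the stated cases. Every point of $\partial\mathbb A$ is the unique maximum or minimum of some $\Phi\circ f$, which gives the last assertion. ∎

### 5.4. The sweep

For admissible $x$, let $\widetilde D=\{u<\theta<z_+(u)\}$. This is the set of points whose trajectory is defined at time $\theta$. Set
$$g=-\log\varrho+\int_\theta^z q\big(\xi,s(u,\xi)\big)\,d\xi .$$
Along a meridian, (5.8) gives $d\log\varrho=q\,dz$. Hence
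$$g_u=-\int_\theta^z M(u,\xi)\,d\xi,\qquad M=-q_ss_u>0. \tag{5.12}$$

Thus $\Gamma=\{z=\theta\}$. By (5.11) this set is compact in $\mathbb A$, and it is contained in $D$. On each meridian, $D$ is an interval that contains all zeros of $z-\theta$. So $z<\theta$ near its lower end and $z>\theta$ near its upper end. Finally, $\widetilde D$ is the intersection of two regions bounded by increasing graphs. This proves (S1) and (S2).

Since $z$ decreases with $\theta$ at fixed $u$, (5.12) gives $g_{u\theta}>0$. This is (T1).

For (T2), place the center of the sphere at $e$. Let $\hat\theta=x\cdot\theta$, which is the coordinate associated with the base point $e$. Write $z=\hat z(\hat\theta,u)$. Conjugation by $\exp(\pi E_3/\beta)$ is an isometry fixing $e$, and its differential is the rotation by $\pi$ about $E_3$. The element $\exp(\pi E_3/\beta)$ acts on $\mathbb R$ by a translation by $T$ modulo $2T$. Symmetry of the sphere therefore gives $\hat z(\hat\theta+T,u+T)=\hat z(\hat\theta,u)+T$. Hence
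$$\hat z(\hat\theta,u+T)-T=\hat z(\hat\theta-T,u)>\hat z(\hat\theta,u).$$
Since $M(u+T,\xi+T)=M(u,\xi)$, we conclude that
$$g_u(\theta,u+T)=-\int_{\theta-T}^{\hat z(\hat\theta,u+T)-T}M(u,\xi)\,d\xi<g_u(\theta,u).$$
This is (T2).

For large $h$, (2.1) gives $cSz_1=\langle dG(v),v\rangle>0$. So $dz\wedge\zeta\neq0$, and $z$ is strictly monotone on meridians. For $x=e$, (2.1) and (5.4) give
$$V=k-\tfrac2h\big(sk'+\tfrac{aS}2k+o(1)\big).$$
On $\Gamma$ we have $V=\varrho k(z)$, so $s=o(1)$ and $\varrho<1$. Thus $g>0$ on $\Gamma$, which proves (S4). We check (S3) in the next subsection.

### 5.5. The equation for $g$

Use coordinates $(\theta,\sigma)$ on $\widetilde D$, where $\sigma=s(u,\theta)$. A bar denotes evaluation of a function of $(z,s)$ at $(\theta,\sigma)$. The derivative in $\theta$ at fixed $u$ is
$$\mathcal D=\partial_\theta+(h-\bar a\bar S)\,\partial_\sigma .$$
Its divergence with respect to $d\theta\,d\sigma$ is $2\bar q$. We have shown that $\mathcal Dz<0$.

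Along the trajectory through $(\theta,\sigma)$, define
$$J(\xi)=\exp\int_\theta^\xi2q,\qquad P(\xi)=\int_\theta^\xi Jq_s,\qquad \Pi(\xi)=\int_\theta^\xi J\mathcal K,\qquad \Lambda(\xi)=\int_\theta^\xi\Pi\,dP .$$
At fixed $\xi$ we have $\partial_\sigma s=J$ and $\partial_\sigma J=2PJ$. When no argument is shown, these four functions are evaluated at $\xi=z$.

Put $R=e^{-g}=\varrho/\sqrt J$ and $r=1/R$. As in (5.12), $g_\sigma=P$. Since $\mathcal K>h^2q_s$, we have
$$R_\sigma=-PR,\qquad P\,\Pi\ge h^2P^2,\qquad 2\Lambda\ge h^2P^2. \tag{5.13}$$

We now evaluate (5.9) on $(\mathcal D,\partial_\sigma)$. We have $V/\sqrt J=Rk(\theta)$ and $\mathcal D\log\sqrt J=q\,\mathcal Dz-\bar q$. So (5.8) gives
$$(\mathcal D-\bar q)(Rk)=R^2\sqrt J\,U,\qquad(\mathcal D+\bar q)(\sqrt J\,U)=J\mu(\mathcal D)\,Rk,$$
with $k=k(\theta)$. The first equation, and then the second, give
$$\sqrt J\,U=rk'-\big((\mathcal D+\bar q)r\big)k,\qquad J\mu(\mathcal D)=-r\big((\mathcal D+\bar q)^2+\bar\kappa\big)r. \tag{5.14}$$
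By (5.7), $\mathcal D\bar q+\bar q^2+\bar\kappa=2h\bar q_s-\bar{\mathcal V}$. Also
$$\zeta(\mathcal D)=R^2J,\qquad\zeta(\partial_\sigma)=0,\qquad\upsilon(\mathcal D)=0,\qquad\upsilon(\partial_\sigma)=J.$$
Thus (5.9) becomes
$$r\big[\mathcal D^2r+2\bar q\,\mathcal Dr+(2h\bar q_s-\bar{\mathcal V})r\big]+R^2\big(J\mathcal Kz_\sigma+J^2\mathcal V\big)=2hq_sJ\,\mathcal Dz. \tag{5.15}$$

Identity (5.10) says that $\frac{d}{d\xi}(J^2\mathcal V)=J^2\mathcal K_s$ along trajectories. Differentiating $\Pi$ therefore gives
$$\Pi_\sigma=J\mathcal Kz_\sigma+\int_\theta^z(2PJ\mathcal K+J^2\mathcal K_s)\,d\xi=J\mathcal Kz_\sigma+2P\Pi-2\Lambda+J^2\mathcal V-\bar{\mathcal V}.$$
Substitute this in (5.15), and use $\mathcal Dz<0$ and $\bar q_s>0$. The result is
$$r(\mathcal D^2r+2\bar q\,\mathcal Dr)+(R^2\Pi)_\sigma+2R^2\Lambda+\bar{\mathcal V}\,(R^2-R^{-2})<0. \tag{5.16}$$

**Verification of (S3).** The conditions $g=g_\sigma=0$ mean that $z=\theta$ and $V=k$. Then (5.14) gives $W=k'-(\mathcal Dg)k$. So a critical zero of $g$ is exactly a point where $y=x^{-1}f$ acts trivially on $\mathbb R^2$ and fixes $z$. This means $y=e$.

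At such a point, put $E=1-\mathcal Dz>0$. From $g_\sigma=P$ and (5.15),
$$g_{\sigma\sigma}=q_sz_\sigma,\qquad \mathcal Dg_\sigma=-q_sE,\qquad \mathcal D^2g=-\mathcal Kz_\sigma-2hq_sE .$$
The Hessian determinant is $-q_s(\mathcal Kz_\sigma^2+2hq_sz_\sigma E+q_sE^2)$. It is negative because $\mathcal K>h^2q_s$.

Finally, for $x=f(p)\exp(\varepsilon p)$, (5.4) gives $\theta=z+\varepsilon s$ and $\log\varrho=\varepsilon aS/2$ to first order. Hence $\partial_\varepsilon g(p)=-aS/2-qs=-a/(2S)<0$. This proves (S3).

### 5.6. A Wirtinger inequality on half a period

**Lemma 5.2.** *Fix $\theta$ and $-1<\sigma_1<\sigma_2<1$. Suppose the trajectory through $(\theta,\sigma_1)$ reaches $\sigma_2$ at some time in $[\theta,\theta+T]$. Then every smooth function $Y$ vanishing at $\sigma_1$ and $\sigma_2$ satisfies*
$$\int_{\sigma_1}^{\sigma_2}\big(h^2Y_\sigma^2+4\mathcal V(\theta,\sigma)Y^2\big)\,d\sigma\ge0 .$$

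*Proof.* In this proof $S=\sqrt{1-\sigma^2}$, $Q=\sigma/S$, and $(\cdot)_+$ denotes the positive part.

**Step 1: a lower bound for the potential.** Let $a_0$ and $\epsilon$ be the values of $a$ and $da/d\vartheta$ at time $\theta$. Use $\Theta=\vartheta-\vartheta(\theta)$ as the time variable, so that $[\theta,\theta+T]$ corresponds to $[0,\pi]$. By (5.1), $a$ is the length of the vector $(\sqrt{A_1}\cos\vartheta,\sqrt{A_2}\sin\vartheta)$. Projecting this vector onto its direction at $\Theta=0$ gives
$$|a_0\cos\Theta+\epsilon\sin\Theta|\le a(\Theta).$$
Taking $\Theta=\pi/2$ gives $\epsilon^2\le A_1+A_2-a_0^2$. By (5.2), $-4\nu\ge\epsilon^2-\beta^2$ at time $\theta$.

Put $\omega=\sqrt{\beta^2+a_0^2}$, $\tilde a=\beta a_0/\omega$ and $\tilde\epsilon=\beta\epsilon/\omega$. At time $\theta$ we have $ab=-\epsilon\omega$. Therefore
$$\begin{aligned}4\mathcal V&\ge\frac{2ha_0}{S^3}+a_0^2Q^2-2\epsilon\omega Q+\epsilon^2-\beta^2\\
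&=\frac{2ha_0}{S^3}+\tilde a^2Q^2-2\beta\tilde\epsilon Q+\Big(\frac{a_0^2Q}{\omega}-\epsilon\Big)^2-\beta^2\\
&\ge\frac{h\tilde a}{S^3}+\tilde a^2Q^2-2\beta\tilde\epsilon Q-\beta^2.\end{aligned} \tag{5.17}$$
Let $\ell(\Theta)=\tilde a\cos\Theta+\tilde\epsilon\sin\Theta$, so that $|\ell|\le a$. By (5.1), the given trajectory satisfies
$$\beta\,\frac{ds}{d\Theta}\le\Big(h-|\ell|\sqrt{1-s^2}\Big)_+. \tag{5.18}$$

**Step 2: a monotone parametrization of the interval.** Let $\sigma_0$ be the point of $[\sigma_1,\sigma_2]$ nearest to $0$. A dot denotes $d/d\Theta$.

- Solve $\beta\dot\sigma=(h-(-\ell)_+S)_+$ forward from $\sigma(0)=\sigma_1$, until it reaches $\sigma_0$ at a time $\Theta^-$.
- Solve $\beta\dot\sigma=(h-\ell_+S)_+$ backward from $\sigma(\pi)=\sigma_2$, until it reaches $\sigma_0$ at a time $\Theta^+$.

The given trajectory passes through $\sigma_0$ at some time $\Theta_0$, and afterwards reaches $\sigma_2$ by time $\pi$. By (5.18) and ODE comparison, both stopping times exist and $\Theta^-\le\Theta_0\le\Theta^+$. Set $\sigma=\sigma_0$ between them. We obtain a nondecreasing Lipschitz map from $[0,\pi]$ onto $[\sigma_1,\sigma_2]$.

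We claim that
$$\beta\dot\sigma+2Q\,\ell\,\dot\sigma\sin\Theta\le h\quad\text{almost everywhere}. \tag{5.19}$$
This is clear if $\dot\sigma=0$ or $\sigma\ell\le0$.

Suppose that $\sigma$, $\ell$ and $\dot\sigma$ are positive at $\Theta$. The function $\ell$ is a positive multiple of $\sin(\,\cdot+\gamma)$, with $0<\gamma<\pi-\Theta$. For $\Theta'\in[\max(\Theta,\pi-\Theta),\pi]$,
$$\sin(\Theta'+\gamma)-\sin(\Theta+\gamma)=2\cos\Big(\gamma+\frac{\Theta+\Theta'}2\Big)\sin\frac{\Theta'-\Theta}2\le0 .$$
So $\ell(\Theta')\le\ell(\Theta)$. Also $S(\Theta')\le S(\Theta)$, since $\sigma$ is positive and nondecreasing. Hence $\dot\sigma(\Theta')\ge\dot\sigma(\Theta)$. Integrating over these values of $\Theta'$,
$$1-\sigma\ge\dot\sigma\min(\Theta,\pi-\Theta)\ge\dot\sigma\sin\Theta .$$
Thus $S^2\ge2\sigma\dot\sigma\sin\Theta$. The left side of (5.19) is therefore at most $(h-\ell S)+\ell S=h$.

The case $\sigma<0$, $\ell<0$ follows from the substitution $(\Theta,\sigma,\tilde\epsilon)\mapsto(\pi-\Theta,-\sigma,-\tilde\epsilon)$. This proves (5.19).

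**Step 3: a Riccati inequality.** Set $Z=\tilde aQ+\beta\cot\Theta$. By (5.17) and (5.19),
$$h\dot Z+\dot\sigma(Z^2-4\mathcal V)\le\frac{\beta}{\sin^2\Theta}\big(-h+\beta\dot\sigma+2Q\ell\dot\sigma\sin\Theta\big)\le0 .$$
It follows that
$$\dot\sigma\,(h^2Y_\sigma^2+4\mathcal VY^2)\ge\dot\sigma\,(hY_\sigma-ZY)^2+\frac d{d\Theta}(hZY^2).$$
Integrate over $(0,\pi)$. The boundary terms vanish because $Y(\sigma(\Theta))=O(\sin\Theta)$. ∎

### 5.7. There is no trapped component

Suppose $\Omega$ is a lifted trapped component. By Lemma 3.2 it is relatively compact. We have $R>1$ in $\Omega$ and $R=1$ on $\partial\Omega$. Put
$$\chi=R-R^{-3},\qquad Y=\tfrac12(R^2-R^{-2}).$$
In this subsection a prime denotes $d/dR$. Multiply (5.16) by $\chi R$ and integrate over $\Omega$ with respect to $d\theta\,d\sigma$. As before, the test function extended by zero is Lipschitz with compact support.

Since $\operatorname{div}\mathcal D=2\bar q$, the first term contributes
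$$\int_\Omega\chi(\mathcal D^2r+2\bar q\,\mathcal Dr)=-\int_\Omega\mathcal D\chi\,\mathcal Dr=\int_\Omega\chi'R^{-2}(\mathcal DR)^2\ge0 .$$
By (5.13), the next two terms contribute
$$\int_\Omega R^3\big[(\chi R)'P\Pi+2\chi\Lambda\big]\ge h^2\int_\Omega(\chi R^2)'R_\sigma^2\ge h^2\int_\Omega Y_\sigma^2 .$$
Here we used $(\chi R^2)'=3R^2+R^{-2}\ge(R+R^{-3})^2=Y'^2$, which holds for $R\ge1$. The last term contributes $\int_\Omega4\bar{\mathcal V}Y^2$. Therefore
$$\int_\Omega\big(h^2Y_\sigma^2+4\bar{\mathcal V}Y^2\big)\,d\theta\,d\sigma<0. \tag{5.20}$$

Consider a component $(\sigma_1,\sigma_2)$ of a slice $\Omega\cap\{\theta=\text{const}\}$. Write $\sigma_1=s(u',\theta)$ and $\sigma_2=s(u'',\theta)$. Lemma 3.2 gives $u'-T\le u''<u'$. Either the trajectory $u'$ exits through $s=1$ by time $\theta+T$, or
$$s(u',\theta+T)=s(u'-T,\theta)\ge s(u'',\theta)=\sigma_2 .$$
In both cases Lemma 5.2 applies. The integral over every slice is thus nonnegative, which contradicts (5.20).

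So there is no trapped component. By Proposition 3.1 and Lemma 5.1, no point of $\overline{\mathbb A}$ maps to a multiple point of $f_{h_0}$.

### 5.8. The caps

It remains to exclude a multiple point $x_0=f_{h_0}(p)=f_{h_0}(-p)$ with $p$ in the open cap $C$ bounded by the curve $s=1$.

By Lemma 5.1, the pair $(h_0,x_0)$ is admissible. Choose a short segment $\{x_0\exp(\xi p):|\xi|\le\varepsilon\}$, and then take $h>h_0$ close to $h_0$. The segment consists of admissible points, and it crosses $f_h(C)$ exactly once, transversally. By Lemma 2.1 its endpoints lie in $B_h$. Join them inside $B_h$. This gives a loop of admissible points that crosses $f_h(C)$ exactly once.

Attach to the disk $f_h(\overline C)$ the half-cylinder
$$(p',\xi)\mapsto f_h(p')\exp(\xi E_3),\qquad p'\in\partial C,\ \xi\ge0 .$$
The result is a proper map of a plane into $X$, because $\exp(\mathbb RE_3)$ is a closed noncompact subgroup.

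No point of the half-cylinder is admissible. Indeed, for $x=f_h(p')\exp(\xi E_3)$, the value of $\theta$ at $p'$ is $\exp(-\xi E_3)\cdot z(p')$. By (5.4) this increases with $\xi$, at the rate $\langle E_3,n\rangle>0$. So $\theta\ge z$ at a point with $s=1$, contrary to (5.11).

The loop therefore has intersection number one, modulo two, with a properly mapped plane in $X\cong\mathbb R^3$. This is impossible. Hence $f_{h_0}$ has no multiple point, contrary to the choice of $h_0$.

Together with §2.1 and Section 4, this proves the Theorem. ∎

## References

- **[AR]** U. Abresch and H. Rosenberg, *A Hopf differential for constant mean curvature surfaces in $\mathbb S^2\times\mathbb R$ and $\mathbb H^2\times\mathbb R$*, Acta Math. 193 (2004); and *Generalized Hopf differentials*, Mat. Contemp. 28 (2005).
- **[Ba]** V. Bangert, *Mather sets for twist maps and geodesics on tori*, Dynamics Reported 1 (1988).
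- **[DM]** B. Daniel and P. Mira, *Existence and uniqueness of constant mean curvature spheres in $\mathrm{Sol}_3$*, J. Reine Angew. Math. 685 (2013).
- **[EGR]** J. M. Espinar, J. A. Gálvez and H. Rosenberg, *Complete surfaces with positive extrinsic curvature in product spaces*, Comment. Math. Helv. 84 (2009).
- **[EM]** J. M. Espinar and P. Mira, *The isoperimetric problem in the Riemannian Heisenberg 3-space*, arXiv:2611.08309.
- **[EO]** J. M. Espinar and I. S. de Oliveira, *Locally convex surfaces immersed in a Killing submersion*, arXiv:1002.1329.
- **[Me]** W. H. Meeks III, *Constant mean curvature spheres in $\mathrm{Sol}_3$*, Amer. J. Math. 135 (2013).
- **[MMP]** W. H. Meeks III, P. Mira and J. Pérez, *Embeddedness of spheres in homogeneous three-manifolds*, arXiv:1601.06619.
- **[MMPR1]** W. H. Meeks III, P. Mira, J. Pérez and A. Ros, *Constant mean curvature spheres in homogeneous three-spheres*, J. Differential Geom. 120 (2022), 307–343.
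- **[MMPR2]** W. H. Meeks III, P. Mira, J. Pérez and A. Ros, *Constant mean curvature spheres in homogeneous three-manifolds*, Invent. Math. 224 (2021); arXiv:1706.09394.
- **[MP]** W. H. Meeks III and J. Pérez, *Constant mean curvature surfaces in metric Lie groups*, Contemp. Math. 570 (2012).
- **[Mi]** J. Milnor, *Curvatures of left invariant metrics on Lie groups*, Adv. Math. 21 (1976).
- **[To]** F. Torralbo, *Rotationally invariant constant mean curvature surfaces in homogeneous 3-manifolds*, Differential Geom. Appl. 28 (2010).
- **[V]** C. Viterbo, *Symplectic topology as the geometry of generating functions*, Math. Ann. 292 (1992).
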